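\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{example}{Example}
\numberwithin{equation}{section}
\newcommand{\Prob}{\mathbf P}
\newcommand{\E}{\mathbf E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\LL}{\mathbb L}
\newcommand{\K}{\mathsf K}
\newcommand{\T}{\mathcal T}
\newcommand{\HH}{\mathcal H}
\newcommand{\ee}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\title[Near-critical LERW and Painlev\'e III]{Near-critical loop-erased random walk\\ and Painlev\'e III}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the near-critical two-point function of the planar loop-erased random walk (LERW) loop. For every killing rate, the probability that a loop through a given edge uses a second edge is expressed by an explicit Fredholm determinant and its resolvent. The scaling limit is rotationally invariant and equals an explicit multiple of $\tau'(r)/r$, where $\tau$ is a Painlev\'e III tau function, namely the difference of the squares of the two Ising scaling functions. Consequently $\tau$ is the distribution function of the distance from the root to a typical step of the loop, and the mean length has an explicit amplitude. We also find the near-critical Green's function of chordal LERW in a half-plane.
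\end{abstract}

\maketitle

\section{Introduction}

Loop-erased random walk (LERW) is the self-avoiding path that is left when the loops of a random walk are removed in the order in which they appear. In the plane, the probability that it uses a given edge has a scaling limit which is determined by conformal covariance \cite{BLV}. If the random walk is killed at a small rate, a correlation length appears and conformal symmetry is lost. The resulting near-critical, or massive, LERW still has a scaling limit \cite{MS,CW}, but its correlation functions now depend in a nontrivial way on the ratio of distance to correlation length. For the Ising model, the corresponding functions were found by Wu, McCoy, Tracy and Barouch \cite{WMTB} in terms of a Painlev\'e III transcendent. We prove the analogous result for LERW, and the transcendent turns out to be the same one.

We use the square lattice $\LL=\{(p,q)\in\Z^2: p+q \text{ odd}\}$ with steps $(\pm1,\pm1)$. The vertex $(p,q)$ is placed at $(p+iq)/\sqrt2$, so that edges have length one. Fix a mass $\delta\in(0,1]$ and put $x=1/(4+\delta^2)$. For $V\subset\LL$, let $G_V(a,b)$ be the sum of $x^{|\omega|}$ over the walks $\omega$ from $a$ to $b$ in $V$, and write $G=G_\LL$. \emph{Massive LERW from $a$ to $b$ in $V$} is the loop erasure of a walk chosen with probability $x^{|\omega|}/G_V(a,b)$.

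Our first object is the massive LERW $\gamma$ in $\LL$ between the endpoints $a,b$ of an edge $e$. Closing $\gamma$ with $e$ gives a loop through $e$. This is the near-critical counterpart of the loop through $0$ and $\infty$ whose local law is the infinite two-sided LERW of \cite{Ltwo,BLV2}. Its partition function is
\[
 g_\delta=x\,G(a,b)\sim\frac1{2\pi}\log\frac1\delta ,\qquad\delta\to0 .
\]
For $r>0$, let $\K_r$ be the operator on $L^2(\R)$ with kernel
\[
 \K_r(u,v)=\frac{e^{-r(\cosh u+\cosh v)/2}}{2\pi\cosh\frac{u-v}2},
\]
and set
\[
 \tau(r)=\det(I-\K_r^2),\qquad \psi(r)=\log\frac{\det(I+\K_r)}{\det(I-\K_r)} .
\]
Writing $K_0,K_1$ for the modified Bessel functions, we have $\psi(r)\sim\frac2\pi K_0(r)$ as $r\to\infty$, and
\begin{equation}\label{P3}
 \psi''+\frac{\psi'}r=\frac12\sinh2\psi,\qquad
 \frac{\tau'}{\tau}=\frac r2\,(\psi'^2-\sinh^2\psi).
\end{equation}
The first equation is a form of Painlev\'e III. The Ising scaling functions below and above the critical temperature are $F_-=\tau^{1/2}\cosh(\psi/2)$ and $F_+=\tau^{1/2}\sinh(\psi/2)$; see \cite{WMTB,MTW}. Thus $\tau=F_-^2-F_+^2$.

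\begin{theorem}\label{thm:1}
Let $\delta\to0$, and let $e'$ be edges with $\delta\dist(e,e')\to r\in(0,\infty)$. Then
\[
 g_\delta\,\delta^{-3/2}\,\Prob\{e'\subset\gamma\}\longrightarrow
 2^{-19/4}\,\big(\psi'(r)^2-\sinh^2\psi(r)\big)\,\tau(r)=2^{-15/4}\,\frac{\tau'(r)}r .
\]
\end{theorem}

The second form of the limit can be integrated over the plane, and this gives $\tau$ a direct probabilistic meaning.

\begin{theorem}\label{thm:2}
As $\delta\to0$,
\[
 \E|\gamma|\sim 2^{-3/4}\pi^2\,\frac{\delta^{-1/2}}{\log(1/\delta)} .
\]
Moreover, if $|\gamma|_r$ is the number of edges of $\gamma$ within distance $r/\delta$ of $e$, then for every $r>0$,
\[
 \frac{\E|\gamma|_r}{\E|\gamma|}\longrightarrow\det(I-\K_r^2).
\]
\end{theorem}

Our last result concerns chordal LERW in the half-plane $H=\{(p,q)\in\LL:p\le0\}$. Let $c_r(u)=e^{-(r/2)\cosh u}\cosh\frac u2$ and $s_r(u)=e^{-(r/2)\cosh u}\sinh\frac u2$, and define
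\begin{align*}
 \mathcal U_r(\xi)&=\int_\R\cos(\xi\sinh u)\,[(I-\K_r)^{-1}c_r](u)\,\cosh u\,du,\\
 \mathcal V_r(\xi)&=\int_\R\sin(\xi\sinh u)\,[(I+\K_r)^{-1}s_r](u)\,\cosh u\,du .
\end{align*}

\begin{theorem}\label{thm:3}
Let $\gamma^H$ be massive LERW in $H$ between two vertices $a_1,a_2$ on the line $p=0$, and let $e$ be an edge with midpoint $z$. Suppose that $\delta a_j\to i\xi_j$ and $\delta z\to-r/2$ as $\delta\to0$, where $r>0$ and $d=|\xi_1-\xi_2|>0$. Then $\delta^{-3/4}\,\Prob\{e\subset\gamma^H\}$ converges to
\[
 \frac{2^{-11/8}\,d}{\pi K_1(d)}\;\tau(r)^{1/2}\exp\Big\{-\frac12\int_r^\infty\sinh\psi\Big\}\,
 \left|\det\begin{bmatrix}\mathcal U_r(\xi_1)&\mathcal U_r(\xi_2)\\ \mathcal V_r(\xi_1)&\mathcal V_r(\xi_2)\end{bmatrix}\right| .
\]
\end{theorem}

All three theorems are derived from exact lattice formulas, Proposition~\ref{main}, which hold at every fixed mass.

Theorem~\ref{thm:3} should be compared with the main result of \cite{BLV}. For $\delta=0$, the probability of using an edge is asymptotic to a constant times $\mathrm{crad}^{-3/4}\sin^3(\pi\,\mathrm{hm})$, where $\mathrm{crad}$ is the conformal radius and $\mathrm{hm}$ is the harmonic measure of a boundary arc. That work builds on Kenyon's computation of the growth exponent \cite{Ken} and on \cite{L14}. It introduces a branch cut, or zipper, and writes the probability as a loop term times a $2\times2$ determinant. The same structure gives the transition probabilities of the two-sided walk in \cite{BLV2}; see also \cite{KW}. Our Section~\ref{sec:two} is a version of this identity with two branch points. The new step is the exact evaluation of both factors, which takes the place of conformal invariance.

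Critical LERW loops are studied in \cite{KK,BD}. Earlier work on the massive model concerns its driving function and field theory \cite{BBK}, convergence of the curves \cite{MS,CW}, and near-critical dimers \cite{BHS,BMR}. To our knowledge, no near-critical scaling function for the density of the path was known. Painlev\'e III was predicted to govern a different polymer quantity, the partition function of self-avoiding loops on a cylinder \cite{FS,Zam}. The link between branch points of massive free fields and Painlev\'e equations goes back to Sato, Miwa and Jimbo \cite{SMJ}. The differential equations for $\det(I\pm\K_r)$ are known \cite{MTW,BL,TW}, and we rederive what we need in the Appendix.

We do not obtain the Green's function for two distant interior endpoints, or the correlations of three or more edges of the loop. In those cases signs alone do not produce the cancellations of Section~\ref{sec:two}.

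\section{Loops through two edges}\label{sec:two}

Let $m$ be the loop measure, which gives weight $x^{|\ell|}/|\ell|$ to each rooted loop $\ell$ of positive length. Let $A_V$ be the adjacency matrix of $V$. For finite $V$, the massive LERW from $a$ to $b$ equals a given self-avoiding walk $\eta$ with probability
\begin{equation}\label{law}
 \frac{x^{|\eta|}}{G_V(a,b)}\,\frac{\det(I-xA_{V\setminus\eta})}{\det(I-xA_V)} .
\end{equation}
The ratio of determinants equals $\exp m\{\ell\subset V:\ell\cap\eta\ne\emptyset\}$, and in this form \eqref{law} holds for infinite $V$ as well; see \cite[Chapter 9]{LL}.

\begin{lemma}\label{cycle}
Let $\Gamma$ be a finite simple plane graph, and let $W$ be a symmetric matrix of nonnegative edge weights with $\|W\|<1$. Let $e=[w_1,w_2]$ and $e'=[w_1',w_2']$ be distinct edges, bordering faces $f$ and $f'$ respectively. Let $\sigma$ assign signs to the edges in such a way that the product of the signs along a simple cycle is $-1$ exactly when the cycle separates $f$ from $f'$. Write $W^\sigma$ for the signed weights and $G^\sigma=(I-W^\sigma)^{-1}$. Then
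\[
 \sum_{C\ni e,e'}W(C\setminus\{e,e'\})\,\det(I-W_{\Gamma\setminus C})
 =\det(I-W^\sigma)\,\big|\det[G^\sigma(w_i',w_j)]_{i,j=1}^2\big| .
\]
The sum is over unoriented simple cycles, $W(\cdot)$ denotes the product of the edge weights, and $\Gamma\setminus C$ is obtained by deleting the vertices of $C$.
\end{lemma}

\begin{proof}
Orient $e$ and $e'$ so that $f$ and $f'$ lie on their left. Let $\Omega$ be the matrix whose only nonzero entries are $\Omega(w_1,w_2)=1=-\Omega(w_2,w_1)$, and define $\Omega'$ in the same way. We compute the coefficient of $ss'$ in $\det(I-W^\sigma-s\Omega-s'\Omega')$ in two ways.

First expand over families of disjoint oriented cycles, each of which contributes minus the product of its entries. A cycle of length two on $e$ or $e'$ has no linear term. A longer cycle that uses just one of $e,e'$ has a linear term which cancels that of its reversal. So only families with a cycle $C$ through both edges remain.

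Such a cycle traverses $e,e'$ both forward or both backward exactly when $f,f'$ are on the same side of it, that is, when $\sigma(C)=1$. The sign coming from $\Omega,\Omega'$ is therefore $\sigma(C)$, for both orientations of $C$. A cycle disjoint from $C$ cannot separate $f$ from $f'$, because both faces touch $C$. Hence the coefficient equals $-2\sigma(e)\sigma(e')$ times the left side of the lemma, which is nonnegative.

On the other hand, the coefficient is
\[
 \det(I-W^\sigma)\,\big[\tr(G^\sigma\Omega)\tr(G^\sigma\Omega')-\tr(G^\sigma\Omega G^\sigma\Omega')\big].
\]
Since $G^\sigma$ is symmetric, the first term in the bracket vanishes, and the bracket equals $2\det[G^\sigma(w_i',w_j)]$.
\end{proof}

The faces of $\LL$ are labeled by the points $(p,q)$ with $p+q$ even. We call the set of vertices with first coordinate $p$ \emph{column $p$}. After a translation, any edge $e$ has endpoints
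\[
 w_1=(-1,0),\qquad w_2=(0,\pm1),
\]
and then it borders $f=(0,0)$. The \emph{zipper at $f$} gives the sign $-1$ to the edges that join a vertex $(0,q)$, $q>0$, to column $-1$. The product of these signs around a face is $-1$ for $f$ and $+1$ for every other face. So a loop has sign $-1$ exactly when it is \emph{odd about $f$}, meaning that its winding number about $f$ is odd. We consider two settings, both with $N\ge1$.

\begin{itemize}
\item \emph{The plane.} Here $V=\LL$, and $e'$ has endpoints $w_1'=(N+1,Q)$ and $w_2'=(N,Q\pm1)$. It borders $f'=(N,Q)$. The signs $\sigma$ consist of the zipper at $f$ and a zipper at $f'$, which gives the sign $-1$ to the edges joining $(N,q)$, $q>Q$, to column $N+1$. By lattice symmetry, any two distant edges can be put in this position with $|Q|\le N+2$.
\item \emph{The half-plane.} Here $V=\{p\le N\}$, the signs $\sigma$ consist of the zipper at $f$ only, and the LERW runs between $a_1=(N,Q_1)$ and $a_2=(N,Q_2)$.
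\end{itemize}

In both settings, let $G_V^\sigma$ be the Green's function for the signed weights, and put
\[
 \T=\exp\big(2m\{\ell\subset V:\sigma(\ell)=-1\}\big).
\]
This is finite because $x<1/4$. We claim that, in the respective settings,
\begin{align}
 g_\delta\,\Prob\{e'\subset\gamma\}&=x^2\,\T\,\big|\det[G^\sigma(w_i',w_j)]\big|,\label{plane}\\
 G_V(a_1,a_2)\,\Prob\{e\subset\gamma^H\}&=x\,\T\,\big|\det[G_V^\sigma(a_i,w_j)]\big|.\label{half}
\end{align}

To see this, first intersect $V$ with a large box. Then $\T=\det(I-xA^\sigma_V)/\det(I-xA_V)$, and \eqref{plane} follows from \eqref{law} and Lemma~\ref{cycle}. For \eqref{half}, add an edge $e'=[a_1,a_2]$ of weight zero and sign $+1$, drawn to the right of column $N$, and take $f'$ to be the unbounded face. All sums over walks and loops involved converge absolutely, so we may let the box grow.

\section{Exact formulas and the scaling limit}

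We first evaluate the right sides of \eqref{plane} and \eqref{half}. We then give the estimates needed to sum over $e'$, and prove the theorems in the last subsection.

\subsection{Signed weights and Wiener--Hopf factorization}

We will use the following notation.

\begin{itemize}
\item Let $\ee=\sqrt{1-16x^2}$ and $k=(1-\ee)/(1+\ee)$. As $\delta\to0$,
\begin{equation}\label{eps}
 \ee\sim\delta/\sqrt2,\qquad(1-k^2)^{-1/4}\sim2^{-3/8}\delta^{-1/4}.
\end{equation}

\item The map $F\mapsto\sum_qF(q)e^{-iq\theta}$ identifies $\ell^2$ of any column with $\HH=L^2((-\frac\pi2,\frac\pi2),d\theta/\pi)$. The inner product is conjugate linear in the first variable. Functions of $\theta$ also stand for multiplication operators, and kernels are taken with respect to $d\theta/\pi$. We write $J$ for the reflection $JF(\theta)=F(-\theta)$, here and on $L^2(\R)$.

\item Put
\[
 \Lambda(\theta)=\sqrt{\sin^2\theta+\ee^2\cos^2\theta},\qquad
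 \rho(\theta)=\frac{1-\Lambda}{4x\cos\theta}=\sqrt{\frac{1-\Lambda}{1+\Lambda}}\le e^{-\Lambda}.
\]
A step to an adjacent column has multiplier $2x\cos\theta$, and $\rho$ is the smaller root of $\rho=2x\cos\theta\,(1+\rho^2)$. So $\rho$ is the multiplier for the first passage to an adjacent column, and $G$ has multiplier $\rho^{|p-p'|}/\Lambda$ between columns $p$ and $p'$. In particular $4g_\delta+1=G(a,a)=\int d\theta/(\pi\Lambda)\sim\frac2\pi\log\frac1\delta$, as stated in the Introduction.

\item We have $\Lambda=\alpha\bar\alpha$, where
\[
 \alpha(\theta)=\Big(\frac{1-ke^{-2i\theta}}{1+k}\Big)^{1/2}=\Lambda^{1/2}e^{i\varphi},\qquad
 2\varphi(\theta)=\arctan\frac{\tan\theta}\ee-\theta .
\]
The function $\varphi=\arg\alpha$ is odd and extends to a smooth $\pi$-periodic function.

\item Let $R$ be the self-adjoint operator with kernel
\[
 R(\theta,\theta')=\frac{\sin(\varphi(\theta)-\varphi(\theta'))}{\sin(\theta-\theta')} .
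\]
The kernel is smooth and $\pi$-antiperiodic in each variable, so $R$ is trace class. It commutes with $J$.

\item To three of the vertices of $f$ we attach the functions
\[
 h_{(-1,0)}=\frac{i\sin\varphi}{2x\cos\theta},\qquad h_{(0,\pm1)}=\sqrt{1+k}\;e^{\mp i(\varphi+\theta)} .
\]
At $f'$ we set $h'_{(N+1,Q)}=h_{(-1,0)}$ and $h'_{(N,Q\pm1)}=h_{(0,\pm1)}$.
\end{itemize}

\begin{proposition}\label{main}
{\rm(i)} In the plane, let $\zeta=\rho^{N/2}e^{iQ\theta/2}$ and $B=\zeta RJ\zeta$. Then for $w\in e$ and $w'\in e'$,
\[
 \T=\frac{\det(I-B^2)}{(1-k^2)^{1/2}},\qquad
 G^\sigma(w',w)=\big\langle h'_{w'},\,\zeta(I-B^2)^{-1}\zeta h_w\big\rangle .
\]
{\rm(ii)} In the half-plane, let $E=\rho^{N+1}$. Then for $w\in e$,
\[
 \T=\frac{\det(I-ERE)}{(1-k^2)^{1/4}},\qquad
 G_V^\sigma(a_j,w)=\Big\langle e^{-iQ_j\theta},\,\frac{\Lambda^{1/2}}{2x\cos\theta}(I-ERE)^{-1}Eh_w\Big\rangle .
\]
\end{proposition}

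For the proof we observe the walk only on a set $S$ consisting of one or two columns. Let $X(v,v')$ be the total weight of the walks of positive length from $v\in S$ to $v'\in S$ with no visit to $S$ in between. Let $X^\sigma$ be its signed version. Both operators have norm at most $4x<1$, and the Green's functions restricted to $S$ are $(I-X)^{-1}$ and $(I-X^\sigma)^{-1}$. Suppose that every negative edge meets $S$ and that $X^\sigma-X$ is trace class. Sorting loops by their number $n$ of visits to $S$ then gives
\begin{equation}\label{trace}
 \T=\exp\sum_{n\ge1}\frac{\tr(X^n-(X^\sigma)^n)}n=\det\big[(I-X)^{-1}(I-X^\sigma)\big].
\end{equation}

Let $\Pi_\pm$ be the projections on $\{\pm q>0\}$ in column $0$, and let $\Sigma=\Pi_--\Pi_+$. The excursions to the left of column $0$ have multiplier $2x\rho\cos\theta=(1-\Lambda)/2$. The zipper at $f$ conjugates this operator by $\Sigma$ and affects no other excursion. It therefore adds $D-\Lambda$ to the block of $I-X$ belonging to column $0$, where
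\[
 D=\tfrac12(\Lambda+\Sigma\Lambda\Sigma)=\Pi_+\Lambda\Pi_++\Pi_-\Lambda\Pi_- .
\]
For $w\in e$, let $j_w$ be the signed hitting distribution of column $0$ from $w$. Thus $j_{(0,\pm1)}=e^{\mp i\theta}$ and $j_{(-1,0)}=\Sigma\rho$.

\begin{lemma}\label{one}
We have $\Lambda^{1/2}D^{-1}\Lambda^{1/2}=I-R$ and $(I-R)\Lambda^{-1/2}j_w=h_w$. Moreover,
\begin{equation}\label{szego}
 \exp\big(2m\{\ell\text{ odd about }f\}\big)=\det(I-R)^{-1}=(1-k^2)^{-1/4}.
\end{equation}
\end{lemma}

\begin{proof}
Multiplication by $\alpha^{\pm1}$ preserves the range of $\Pi_+$, and multiplication by $\bar\alpha^{\pm1}$ preserves that of $\Pi_-$. Hence
\[
 D\alpha^{-1}\Pi_+\bar\alpha^{-1}=\Pi_+\bar\alpha\Pi_+\bar\alpha^{-1}=\Pi_+ .
\]
Together with the corresponding identity for $\Pi_-$, this gives
\begin{equation}\label{Dinv}
 D^{-1}=\alpha^{-1}\Pi_+\bar\alpha^{-1}+\bar\alpha^{-1}\Pi_-\alpha^{-1}.
\end{equation}
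It follows that
\[
 \Lambda^{1/2}D^{-1}\Lambda^{1/2}=I+e^{-i\varphi}[\Pi_+,e^{i\varphi}]-e^{i\varphi}[\Pi_+,e^{-i\varphi}].
\]
For smooth $\pi$-periodic $F$, the commutator $[\Pi_+,F]$ has kernel
\[
 \frac{F(\theta')-F(\theta)}{2i\sin(\theta-\theta')},
\]
as one checks on $F=e^{2in\theta}$. This proves the first claim.

The second claim says that $\Lambda^{1/2}D^{-1}j_w=h_w$. For $w=(0,1)$ it follows from \eqref{Dinv} and $\Pi_+(\bar\alpha^{-1}e^{-i\theta})=\sqrt{1+k}\,e^{-i\theta}$. The case $w=(0,-1)$ is symmetric. For $w=(-1,0)$, write
\[
 \bar\alpha^{-1}\rho=\frac{1-\alpha}{4x\cos\theta}+\frac{\bar\alpha^{-1}-1}{4x\cos\theta}.
\]
Since $\alpha(\pi/2)=1$, the two terms lie in the ranges of $\Pi_+$ and $\Pi_-$ respectively. So $D^{-1}\Pi_+\rho=(\alpha^{-1}-1)/(4x\cos\theta)$, and $D^{-1}\Pi_-\rho$ is the complex conjugate. Subtracting and multiplying by $\Lambda^{1/2}$ gives $h_{(-1,0)}$.

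The first equality in \eqref{szego} is \eqref{trace} with $V=\LL$ and $S$ equal to column $0$, for which $I-X=\Lambda$. To compute the value, cut the zipper off at the face $(0,2n)$, and let $\Pi$ be the projection on $\{0<q<2n\}$. Then
\[
 I-X^\sigma=\Pi\Lambda\Pi+(I-\Pi)\Lambda(I-\Pi).
\]
By the Schur complement formula, \eqref{trace} equals the product of the $n\times n$ Toeplitz determinants $\det(\Pi\Lambda\Pi)$ and $\det(\Pi\Lambda^{-1}\Pi)$.

The strong Szeg\H{o} theorem \cite{BS} states that for a smooth positive symbol $\exp\sum c_jz^j$, the $n\times n$ Toeplitz determinant is asymptotic to $\exp(nc_0+\sum_{j\ge1}jc_jc_{-j})$. For $\Lambda$, with $z=e^{-2i\theta}$, we have $c_{\pm j}=-k^j/(2j)$. So the product tends to $(1-k^2)^{-1/2}$. The measure of the loops that are odd about both $f$ and $(0,2n)$ tends to zero. Hence this limit is the square of the left side of \eqref{szego}.
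\end{proof}

\begin{proof}[Proof of Proposition~\ref{main}]
Let $Y=(I-R)^{-1}-I=R(I-R)^{-1}$. By Lemma~\ref{one}, $D-\Lambda=\Lambda^{1/2}Y\Lambda^{1/2}$, which is trace class.

(i) Let $S$ consist of columns $0$ and $N$, and put $E=\rho^N$. Let $U=e^{-iQ\theta}$ be translation by $Q$, and let $R'=URU^*$ and $Y'=UYU^*$. With
\[
 M=\begin{bmatrix}I&E\\E&I\end{bmatrix},\qquad \mathcal Y=\begin{bmatrix}Y&0\\0&Y'\end{bmatrix},
\]
we have $I-X=\Lambda^{1/2}M^{-1}\Lambda^{1/2}$ and $I-X^\sigma=\Lambda^{1/2}(M^{-1}+\mathcal Y)\Lambda^{1/2}$. Now factor
\[
 I+M\mathcal Y=\begin{bmatrix}I&ER'\\ER&I\end{bmatrix}\begin{bmatrix}(I-R)^{-1}&0\\0&(I-R')^{-1}\end{bmatrix}.
\]
By \eqref{trace} and \eqref{szego}, $\T=(1-k^2)^{-1/2}\det(I-ERER')$. In particular, $I-ERER'$ is invertible. The lower left block of $(M^{-1}+\mathcal Y)^{-1}=(I+M\mathcal Y)^{-1}M$ is
\[
 (I-R')(I-ERER')^{-1}E(I-R).
\]
Split a walk from $w$ to $w'$ at its first visit to column $0$ and its last visit to column $N$. Lemma~\ref{one} then gives
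\[
 G^\sigma(w',w)=\big\langle Uh'_{w'},(I-ERER')^{-1}Eh_w\big\rangle .
\]
Finally, $U^*E=\zeta^2$ and $EU=J\zeta^2J$, so $U^*ERER'U=(\zeta^2RJ)^2$. Moving one factor $\zeta$ around the determinant and through the resolvent gives (i).

(ii) Let $S$ be column $0$. By reflection in column $N+1$, the multiplier of $G_V$ is $(1-E^2)/\Lambda$ on column $0$. Between columns $0$ and $N$ it is $E(\rho^{-1}-\rho)/\Lambda=E/(2x\cos\theta)$. Thus
\[
 I-X^\sigma=\Lambda^{1/2}\big((1-E^2)^{-1}+Y\big)\Lambda^{1/2}.
\]
Since $I+Y(1-E^2)=(I-R)^{-1}(I-RE^2)$, the formula for $\T$ follows from \eqref{trace} and \eqref{szego}. The same identity shows that the restriction of $G_V^\sigma(\cdot,w)$ to column $0$ is
\[
 (I-X^\sigma)^{-1}j_w=\Lambda^{-1/2}(1-E^2)(I-RE^2)^{-1}h_w .
\]
After its last visit to column $0$, a walk ending in column $N$ meets no signs. So we pass from column $0$ to column $N$ by multiplying by the ratio of the two multipliers above. This gives (ii).
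\end{proof}

\subsection{Random walk estimates}

The first lemma controls the edges that are very close to $e$, or very far from it, on the scale $1/\delta$.

\begin{lemma}\label{bound}
There exist $c>0$ and $C,n_0<\infty$ such that if $n=\dist(e,e')\ge n_0$, then
\[
 g_\delta\,\delta^{-3/2}\,\Prob\{e'\subset\gamma\}\le C\,\Phi(\delta n),\qquad
 \Phi(r)=\frac{\min\{1,r^c\}}{r^2}\,\log^2\Big(2+\frac1r\Big)\,e^{-cr}.
\]
Moreover, $\det(I-B^2)\le C(\delta n)^c$.
\end{lemma}

\begin{proof}
A loop is negative when it is odd about exactly one of $f,f'$. By \eqref{szego} and Proposition~\ref{main},
\[
 \det(I-B^2)=(1-k^2)^{1/2}\,\T=\exp\big(-4m\{\ell\text{ odd about both }f\text{ and }f'\}\big).
\]
Let $L$ be a power of two with $2n\le L\le1/\delta$. Consider the loops with length in $[L^2,2L^2]$ that avoid the disk of radius $L$ about $f$ and wind once around it. Their massless measure is bounded below, by the local limit theorem and the invariance principle for bridges. The mass costs a factor of at least $e^{-1/2}$. Summing over $L$ gives $\det(I-B^2)\le C\min\{1,(\delta n)^c\}$.

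We next bound $G^\sigma$ by a reflection argument like the one in \cite[Section 3.2]{BLV2}. For $w\in e$, let $H^\sigma(w,\cdot)$ be the signed exit distribution from the disk of radius $n/4$ centered at $f$. The line through $w$ and the center of $f$ is a symmetry axis of $\LL$, and it meets edges only at vertices. Consider the ray of this line that starts at the center of $f$ and points away from $w$.

If a walk hits the ray before leaving the disk, reflect the part before the first hit in the line. This operation is an involution. It changes the sign of the walk, since the original part and its mirror image form a loop that winds once about $f$ and not at all about $f'$. So only the walks that avoid the ray contribute. By the Beurling estimate \cite[Section 6.8]{LL}, simple random walk from $w$ reaches distance $n/4$ without hitting the ray with probability $O(n^{-1/2})$. Hence
\[
 \sum_v|H^\sigma(w,v)|\le Cn^{-1/2}.
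\]

Apply this bound at both ends of a walk from $w$ to $w'$. Using the multiplier of $G$ and $\Lambda\asymp\ee+|\theta|$, we get
\begin{align*}
 |G^\sigma(w',w)|\le\frac Cn\sup_{|v-v'|\ge n/3}G(v,v')
 &\le\frac Cn\int_0^\infty\frac{e^{-cn(\ee+\theta)}}{\ee+\theta}\,d\theta\\
 &\le\frac Cn\log\Big(2+\frac1{\delta n}\Big)e^{-c\delta n}.
\end{align*}
The lemma now follows from \eqref{plane} and \eqref{eps}.
\end{proof}

\begin{lemma}\label{norm}
In the half-plane, if $\ee|Q_1-Q_2|\to d\in(0,\infty)$ as $\delta\to0$, then
\[
 G_V(a_1,a_2)\sim\frac{4\ee^2K_1(d)}{\pi d}.
\]
\end{lemma}

\begin{proof}
The multiplier of $G_V$ on column $N$ is $(1-\rho^2)/\Lambda=2/(1+\Lambda)$. Put $Q=Q_1-Q_2$, which is even. Two integrations by parts give
\[
 Q^2G_V(a_1,a_2)=-\int e^{iQ\theta}\Big(\frac2{1+\Lambda}\Big)''\,\frac{d\theta}\pi .
\]
Since $\Lambda''+\Lambda=\ee^2\Lambda^{-3}$,
\[
 -\Big(\frac2{1+\Lambda}\Big)''=\frac{2\ee^2}{\Lambda^3(1+\Lambda)^2}-\frac{2\Lambda}{(1+\Lambda)^2}-\frac{4\Lambda'^2}{(1+\Lambda)^3}.
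\]
The last two terms converge in $L^1$ as $\ee\to0$, so their contribution tends to zero by the Riemann--Lebesgue lemma. With $\theta=\ee y$, the contribution of the first term tends to
\[
 \frac2\pi\int_\R\frac{e^{idy}\,dy}{(1+y^2)^{3/2}}=\frac4\pi\,d\,K_1(d).\qedhere
\]
\end{proof}

\subsection{Proofs of the theorems and an example}

For complex $s,t$ with positive real parts, put
\[
 \zeta_{s,t}(u)=\exp\Big\{-\frac{se^u+te^{-u}}4\Big\},\qquad
 \K_{s,t}(u,v)=\frac{\zeta_{s,t}(u)\,\zeta_{s,t}(v)}{2\pi\cosh\frac{u-v}2}.
\]
Then $\K_{r,r}=\K_r$. Since $\int du/(2\pi\cosh\frac u2)=1$, we have $\|\K_{s,t}\|\le\sup|\zeta_{s,t}|^2<1$. Let $\chi_\pm=e^{\pm u/2}\zeta_{s,t}$, and write $(\cdot,\cdot)$ for the bilinear pairing on $L^2(\R)$. For $i,j\in\{+,-\}$, put
\[
 b_{ij}=\big(\chi_i,(I-\K_{s,t}^2)^{-1}\chi_j\big).
\]
The following facts are proved in the Appendix.

\begin{proposition}\label{painleve}
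The equations \eqref{P3} hold. If $t=\bar s$ and $|s|=r$, then
\[
 \det(I-\K_{s,t}^2)=\tau(r),\qquad b_{++}b_{--}-b_{+-}^2=\pi^2\big(\psi'(r)^2-\sinh^2\psi(r)\big)>0 .
\]
Moreover, $\det(I-\K_rJ)=\tau(r)^{1/2}\exp\{-\frac12\int_r^\infty\sinh\psi\}$.
\end{proposition}

To take the scaling limit, put $\theta=\ee y$ and extend functions by zero to $y\in\R$. The measure $d\theta/\pi$ becomes $(\ee/\pi)\,dy$, and $R$ becomes the operator on $L^2(\R,dy)$ with kernel $\ee R(\ee y,\ee y')/\pi$.

We have $|\varphi'|\le k/(1-k)\le1/(2\ee)$ everywhere. We also have $|\varphi'|\le1$ for $\frac\pi4\le|\theta|\le\frac\pi2$, and $\varphi(\pm\frac\pi2)=0$. Hence, uniformly in $\delta$,
\begin{equation}\label{dom}
 \ee|R|\le C,\qquad|h_w|\le C,\qquad\rho(\ee y)\le e^{-2\ee|y|/\pi}.
\end{equation}
Pointwise, $2\varphi(\ee y)\to\arctan y$, and both $\Lambda(\ee y)/\ee$ and $-\ee^{-1}\log\rho(\ee y)$ tend to $\sqrt{1+y^2}$.

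We describe the limits in the variable $u$, where $y=\sinh u$, by means of the unitary map $F\mapsto\sqrt{\cosh u}\,F(\sinh u)$. The basic identity is
\[
 \sqrt{\cosh u}\;e^{\frac i2\arctan\sinh u}=\cosh\tfrac u2+i\sinh\tfrac u2 .
\]
It shows that the limiting kernel of $RJ$ is
\begin{equation}\label{limR}
 \frac{\sinh\frac{u+v}2}{\pi(\sinh u+\sinh v)}=\frac1{2\pi\cosh\frac{u-v}2},
\end{equation}
and that the limits of $h_{(-1,0)}$ and $h_{(0,\pm1)}$ are, respectively,
\begin{equation}\label{limh}
 2i\sinh\tfrac u2\qquad\text{and}\qquad\sqrt2\,\big(\cosh\tfrac u2\mp i\sinh\tfrac u2\big).
\end{equation}
For either sign, the matrix expressing the pair \eqref{limh} in the basis $(\cosh\frac u2,\sinh\frac u2)$ has determinant of modulus $2\sqrt2$. In the basis $(e^{u/2},e^{-u/2})$ the modulus is $\sqrt2$.

\begin{proof}[Proof of Theorem~\ref{thm:1}]
Place $e,e'$ as in Section~\ref{sec:two}, with $|Q|\le N+2$. It is enough to treat subsequences along which $\ee(N-iQ)$ converges. The limit $s$ satisfies $|s|=r$ and $\operatorname{Re}s>0$, and the multiplier $\zeta$ converges to $\zeta_{s,\bar s}$.

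By \eqref{dom}, \eqref{limR} and dominated convergence, $B\to\K_{s,\bar s}$ in Hilbert--Schmidt norm. Likewise, the functions $\zeta h_w$ and $\zeta\overline{h'_{w'}}$ converge in $L^2$. So $\det(I-B^2)\to\tau(r)$, and $(I-B^2)^{-1}$ converges in norm. By Proposition~\ref{main}(i), \eqref{limh} and Proposition~\ref{painleve},
\[
 \big|\det[G^\sigma(w_i',w_j)]\big|\sim\Big(\frac\ee\pi\Big)^2\cdot2\,(b_{++}b_{--}-b_{+-}^2)\sim\delta^2\,(\psi'^2-\sinh^2\psi).
\]
By \eqref{eps}, $\T\sim2^{-3/4}\delta^{-1/2}\tau(r)$. Inserting these in \eqref{plane}, with $x^2\to2^{-4}$, gives the first form of the limit. The second form follows from \eqref{P3}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:2}]
Theorem~\ref{thm:1} holds along arbitrary sequences, and its limit is continuous. So the convergence is uniform when $\delta\dist(e,e')$ stays in a compact subset of $(0,\infty)$. Lemma~\ref{bound} controls the remaining edges, since $\int_0^\infty r\Phi(r)\,dr<\infty$. The exceptions are the boundedly many edges within distance $n_0$ of $e$, which contribute $O(g_\delta\delta^{1/2})$ to the quantity below.

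There are two edges per unit area. Therefore, for $0<r\le\infty$,
\[
 g_\delta\,\delta^{1/2}\,\E|\gamma|_r\longrightarrow2\cdot2^{-15/4}\int_0^r\frac{\tau'(v)}v\,2\pi v\,dv
 =2^{-7/4}\pi\,\big(\tau(r)-\tau(0+)\big).
\]
The last assertion of Lemma~\ref{bound} gives $\tau(r)\le Cr^c$, so $\tau(0+)=0$. Since $\tau(\infty)=1$ and $g_\delta\sim\frac1{2\pi}\log\frac1\delta$, both statements follow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:3}]
After a translation we are in the half-plane setting of Section~\ref{sec:two}, with $\ee N\to r/2$ and $\ee Q_j\to\xi_j$. As above, $ERE\to\K_rJ$ in Hilbert--Schmidt norm. By \eqref{dom}, the rescaled kernel of $ERE$ is bounded by $Ce^{-c|y|-c|y'|}$, and it converges pointwise, including on the diagonal. Hadamard's inequality and dominated convergence in the Fredholm series now give
\[
 \T\sim2^{-3/8}\,\delta^{-1/4}\det(I-\K_rJ).
\]

The function $F_w=(I-ERE)^{-1}Eh_w$ converges in $L^2(dy)$. We can write it as $F_w=E(h_w+REF_w)$, where the bracket is uniformly bounded and converges pointwise. Also $E/\cos\theta\le\rho^N$ and $\Lambda\le\ee\sqrt{1+y^2}$. So dominated convergence applies to the integral in Proposition~\ref{main}(ii). If $\hat h_w$ denotes the limit \eqref{limh}, we obtain
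\[
 \ee^{-3/2}G_V^\sigma(a_j,w)\longrightarrow\frac2\pi\int_\R e^{i\xi_j\sinh u}\,\big[(I-\K_rJ)^{-1}\zeta_{r,r}\hat h_w\big](u)\,\cosh u\,du .
\]
The operator $\K_rJ$ acts as $\K_r$ on even functions and as $-\K_r$ on odd ones. So the integral equals $\mathcal U_r(\xi_j)$ if $\hat h_w$ is replaced by $\cosh\frac u2$, and $i\mathcal V_r(\xi_j)$ if it is replaced by $\sinh\frac u2$. Hence
\[
 \ee^{-3}\big|\det[G_V^\sigma(a_i,w_j)]\big|\longrightarrow\frac{8\sqrt2}{\pi^2}\,\big|\mathcal U_r(\xi_1)\mathcal V_r(\xi_2)-\mathcal U_r(\xi_2)\mathcal V_r(\xi_1)\big| .
\]
We insert this in \eqref{half} and use Lemma~\ref{norm} and Proposition~\ref{painleve}. The prefactor is
\[
 \frac14\cdot2^{-3/8}\delta^{-1/4}\cdot\frac{8\sqrt2\,\ee^3}{\pi^2}\cdot\frac{\pi d}{4\ee^2K_1(d)}
 \sim\frac{2^{-11/8}\,d}{\pi K_1(d)}\,\delta^{3/4}.\qedhere
\]
\end{proof}

We end with a consequence for ordinary random walk, in which no mass appears.

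\begin{example}
Let $S$ be simple random walk on $\Z^2$ started at $0$. Let $\lambda_n$ be the expected number of steps in the loop erasure of $S[0,2n-1]$, given that $S_{2n}=0$. Put $t=16x^2=1-\ee^2$. Summing over the four possible last steps and using the proof of Theorem~\ref{thm:2}, we get
\[
 \sum_{n\ge1}t^n\,\Prob\{S_{2n}=0\}\,\lambda_n=4g_\delta\,\E|\gamma|\sim\pi(1-t)^{-1/4},\qquad t\uparrow1 .
\]
By Karamata's theorem, $\sum_{n\le N}\Prob\{S_{2n}=0\}\lambda_n\sim\pi N^{1/4}/\Gamma(5/4)$. Since $\Prob\{S_{2n}=0\}\sim1/(\pi n)$, summation by parts gives
\[
 \frac1N\sum_{n\le N}\lambda_n\sim\frac{4\pi^2}{5\,\Gamma(1/4)}\,N^{1/4}.
\]
\end{example}

\section*{Appendix: Proof of Proposition~\ref{painleve}}

We follow the rank-one method of \cite{BL,TW}. Write $\K=\K_{s,t}$, and write $F\otimes F'$ for the operator with kernel $F(u)F'(v)$. Differentiating the kernel gives
\[
 \partial_s\K=-\frac{\chi_+\otimes\chi_+}{4\pi},\qquad
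 \partial_t\K=-\frac{\chi_-\otimes\chi_-}{4\pi},\qquad
 \partial_t\chi_+=-\frac{\chi_-}4 .
\]
Integrating the first formula from $s$ to $s+\infty$ shows that $\K$ is trace class and holomorphic in trace norm. Put $\Delta_\pm=\det(I\pm\K)$.

A translation of $u$ by $c\in\R$ replaces $(s,t)$ by $(se^c,te^{-c})$ and multiplies $\chi_\pm$ by $e^{\pm c/2}$. So $\Delta_\pm$ and $b_{++}b_{--}-b_{+-}^2$ are constant along $(s,t)=(re^c,re^{-c})$. By analytic continuation this remains true for $|\operatorname{Im}c|<\pi/2$, which covers the case $t=\bar s$. From now on $s,t>0$, and $\Delta_\pm$ are functions of $r=\sqrt{st}$.

Let $\beta_\pm=(\chi_+,(I\pm\K)^{-1}\chi_-)/(2\pi)$. The kernel
\[
 e^{u-v}\K(u,v)=-\K(u,v)+\pi^{-1}\chi_+(u)\chi_-(v)
\]
has the same Fredholm series as $\K$. By the formula for a rank-one perturbation, $\Delta_\mp=\Delta_\pm(1\mp2\beta_\pm)$. In other words,
\[
 1\mp2\beta_\pm=e^{\mp\psi}.
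\]
Next, $\partial_s\log\Delta_\pm=\mp(\chi_+,(I\pm\K)^{-1}\chi_+)/(4\pi)$. Differentiating in $t$, we get
\[
 \partial_t\partial_s\log\Delta_\pm=\frac{\pm\beta_\pm-\beta_\pm^2}4=\frac{1-e^{\mp2\psi}}{16}.
\]
On functions of $r$ we have $4\partial_s\partial_t=\partial_r^2+r^{-1}\partial_r$. The difference of the two equations is therefore the first equation in \eqref{P3}. Their sum is
\[
 (r\tau'/\tau)'=-r\sinh^2\psi .
\]
By the first equation in \eqref{P3}, the function $\frac12r^2(\psi'^2-\sinh^2\psi)$ also has derivative $-r\sinh^2\psi$. Both functions tend to zero as $r\to\infty$, because $\K_r$ and $\partial_r\K_r$ are exponentially small in trace norm. This proves the second equation in \eqref{P3}. We also see that $\psi\sim2\tr\K_r=\frac2\pi K_0(r)$.

Now take $s=t=r$. From $2(I-\K^2)^{-1}=(I+\K)^{-1}+(I-\K)^{-1}$ we get
\[
 \tfrac12\psi'=\partial_s\psi=-\frac{b_{++}}{2\pi},\qquad b_{+-}=\pi(\beta_++\beta_-)=\pi\sinh\psi .
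\]
By symmetry $b_{--}=b_{++}$, and the formula for $b_{++}b_{--}-b_{+-}^2$ follows. This quantity is positive because it is a Gram determinant for the positive definite operator $(I-\K_r^2)^{-1}$.

Finally, $J$ commutes with $\K_r$ and exchanges $\chi_+$ and $\chi_-$. Hence
\[
 \det(I-\K_rJ)\det(I+\K_rJ)=\tau(r),
\]
and
\[
 \frac d{dr}\log\frac{\det(I-\K_rJ)}{\det(I+\K_rJ)}=-2\tr\big[(I-\K_r^2)^{-1}J\,\partial_r\K_r\big]=\frac{b_{+-}}\pi=\sinh\psi .
\]
Integrating from $r$ to $\infty$ gives the last formula of the proposition.\qed

\end{document}
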